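# Canonical heights for plane polynomial maps of arbitrary topological degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** Jonsson and Wulcan studied the canonical height of a plane polynomial map with dynamical degrees $\lambda_2<\lambda_1$. They showed that it vanishes only at points of arithmetic degree less than $\lambda_1$, and conjectured the same whenever $\lambda_2<\lambda_1^2$. We prove their conjecture. We also prove Silverman's positivity conjecture, and hence the Kawaguchi–Silverman conjecture, for all plane polynomial maps outside one exceptional class. Exceptional maps are finite, and their dynamical degrees are coprime integers with $\lambda_1<\lambda_2<\lambda_1^2$.

## 1. Introduction

Let $f:\mathbb A^2\to\mathbb A^2$ be a dominant polynomial map over $k=\overline{\mathbb Q}$. Let $\lambda_1=\lim(\deg f^n)^{1/n}$, and let $\lambda_2\le\lambda_1^2$ be the topological degree. **We assume throughout that $\lambda_1>1$.** By [FJ1], $\deg f^n\asymp n^l\lambda_1^n$ with $l\in\{0,1\}$, and $l=0$ if $\lambda_2<\lambda_1^2$. With $h$ the logarithmic Weil height, the canonical height and the arithmetic degree of $P\in\mathbb A^2(k)$ are
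$$\hat h(P)=\limsup_{n\to\infty}\frac{h(f^nP)}{n^l\lambda_1^n},\qquad \alpha(P)=\lim_{n\to\infty}\max\{1,h(f^nP)\}^{1/n}.$$
Clearly $\hat h\circ f=\lambda_1\hat h$. We consider three conjectures.

* **(JW)** [JW, Conjecture 2.4]. $\hat h$ is finite. If $\lambda_2<\lambda_1^2$, then $\hat h(P)=0$ implies $\alpha(P)<\lambda_1$.
* **(S)** [S, Conjecture 3]. If the orbit of $P$ is Zariski dense, then $\hat h(P)>0$.
* **(KS)** [S, KS]. If the orbit of $P$ is Zariski dense, then $\alpha(P)=\lambda_1$.

### Previous results

* For $\lambda_2<\lambda_1$, Jonsson and Wulcan [JW] proved that $\hat h$ is a finite limit, that $\hat h\not\equiv0$, and that $\hat h(P)=0$ implies $\alpha(P)\le\lambda_2$.
* Matsuzawa–Wang [MW] and Xie [X2] proved (KS) for surface maps with $\lambda_2<\lambda_1$ or $\lambda_2=\lambda_1^2$. With [JW], this gives (S) for $\lambda_2<\lambda_1$.
* By Matsuzawa [M] and Xie's dynamical Mordell–Lang theorem [X1], $\alpha(P)$ exists, and equals $\lambda_1$ or $\lambda_2/\lambda_1$ for dense orbits.
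* For rational surface maps, Hu and Song [HS] recently proved that $h(f^nP)=O(\lambda_1^n)$ if $\lambda_2<\lambda_1^2$, and $h(f^nP)=O(n^2\lambda_1^n)$ in general.

In the range $\lambda_1\le\lambda_2<\lambda_1^2$, the three conjectures were, to my knowledge, known only for special maps, such as monomial maps [S] and, for (KS), endomorphisms of projective surfaces [MSS].

### New results

**Theorem A.** *Conjecture (JW) is true. More precisely, $\hat h$ is always finite. If $\lambda_2<\lambda_1^2$, then $\hat h\not\equiv0$, and each $P\in\mathbb A^2(k)$ satisfies exactly one of the following:*

1. *$h(f^nP)\asymp\lambda_1^n$ as $n\to\infty$;*
2. *$\hat h(P)=0$, $\alpha(P)<\lambda_1$ and $\alpha(P)\le\lambda_2$.*

*If moreover the orbit of $P$ is Zariski dense, then $\lambda_1^{-n}h(f^nP)$ converges.*

Convergence can fail for non-dense orbits already when $\lambda_2=\lambda_1$; see Example 6.1.

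Call $f$ **exceptional** if all three of the following hold.

* (a) $f$ is a finite morphism.
* (b) $\lambda_1$ is an integer coprime to $\lambda_2$, and $\lambda_1<\lambda_2<\lambda_1^2$.
* (c) For some $r\ge1$ and some number field $K$ of definition, there is a real valuation $w$ of $K(x,y)$, trivial on $K$ and negative on $x$ or $y$, with $w(\phi\circ f^r)=(\lambda_2/\lambda_1)^rw(\phi)$ for all $\phi$.

**Theorem B.** *If $f$ is not exceptional, then every point with Zariski dense orbit satisfies*
$$h(f^nP)\asymp\deg f^n.$$
*In particular (S) and (KS) hold for $f$.*

Thus (S) and (KS) hold if $f$ is not proper, or $\lambda_1$ is irrational, or $\gcd(\lambda_1,\lambda_2)>1$, or $\lambda_2\le\lambda_1$, or $\lambda_2=\lambda_1^2$.

I do not prove (S) or (KS) for exceptional maps. For instance, I cannot decide them for $(x,y)\mapsto(y,y^2-x^3)$. Theorem A does apply to exceptional maps, and shows that (S) and (KS) are equivalent for them.

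### Method

Normalized heights along a dense orbit converge to one of the two eigenclasses $\theta_*,\theta^*$ of [BFJ] (§3). In the first case, auxiliary polynomials in the style of Runge and Mahler give $\hat h(P)>0$ (§4). In the second case, integrality of the orbit forces $\theta^*$ to be a finite sum of valuations, and we deduce that $f$ is exceptional (§5).

Regarding limits of heights as nef classes is the viewpoint of Ben Yaacov and Hrushovski's globally valued fields. The arithmetic use of valuations at infinity is inspired by [X1], which also studies maps for which $\theta^*$ has finite support.

## 2. Preliminaries

Write $\lambda=\lambda_1$, $\mu=\lambda_2/\lambda_1$, $P_n=f^n(P)$ and $h_n=h(P_n)$.

### 2.1. Heights

Let $f$ and $P$ be defined over a number field $K$. For each place $v$ of $K$, fix an absolute value $|\cdot|_v$ on $k$ that induces $v$ and extends a standard absolute value of $\mathbb Q$. On $\mathbb A^2(K)$,
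$$h=\sum_vn_v\tau_v,\qquad \tau_v=\log\max\{1,|x|_v,|y|_v\},\qquad n_v=\frac{[K_v:\mathbb Q_v]}{[K:\mathbb Q]}.$$
Let $S$ be a finite set of places, containing the archimedean ones, outside which $f$ and $P$ are integral. Then $\tau_v(P_n)=0$ for $v\notin S$. *Liouville's inequality* says that $|\log|\xi|_v|\le[\mathbb Q(\xi):\mathbb Q]h(\xi)$ for $\xi\in k^*$.

**Lemma 2.1.** *The coefficient vector of $f^m$ has height $O(m^l\lambda^m)$, and $h\circ f^m\le Cm^l\lambda^m(h+1)$ for all $m\ge1$. In particular $\hat h$ is finite.*

*Proof.* Let $\|\cdot\|_v$ be the $\ell^1$-norm of the coefficients if $v$ is archimedean, and the Gauss norm otherwise. Write $f=(f_1,f_2)$ and $c_v=\log\max\{1,\|f_1\|_v,\|f_2\|_v\}$. Then $\log\|Q\circ f\|_v\le\log\|Q\|_v+c_v\deg Q$. So the components of $f^m$ have log-norm at most $c_v\sum_{j<m}\deg f^j$, and
$$\tau_v\circ f^m\le(\deg f^m)\tau_v+c_v\sum_{j<m}\deg f^j.$$
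Sum over $v$. ∎

### 2.2. Classes

A *model* is a smooth projective surface with a birational morphism to $\mathbb P^2_k$. We identify divisors on models with their pullbacks to higher models. Let $L$ be the line at infinity.

The space $\mathcal C=\varinjlim\operatorname{Pic}(X)_{\mathbb R}$ has countable dimension. Let $\mathcal H$ be its completion for the norm $\|a\|^2=2(a\cdot L)^2-a^2$. The map $f$ induces a bounded operator $f^*$ on $\mathcal H$, compatible with iteration. Its adjoint $f_*$ for the intersection form satisfies $f_*f^*=\lambda_2$ [BFJ]. If $a\cdot L=b\cdot L=1$, then
$$2\,a\cdot b=\|a-b\|^2+a^2+b^2.\tag{2.1}$$

A divisor is *at infinity* if it is supported over $L$. Such a divisor is determined by its class. For polynomials $Q_1,\dots,Q_r$, the *polar divisor* $D(Q_1,\dots,Q_r)$ is the pullback of the hyperplane at infinity by $[1:Q_1:\dots:Q_r]$.

Polar divisors defined over $K$ span the divisors at infinity defined over $K$. Indeed, a blowup of $\mathbb P^2$ at infinity carries an ample effective divisor whose support is the whole boundary. So every integral divisor at infinity is a difference of two very ample effective divisors at infinity.

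### 2.3. Valuations

In this subsection $K=k$ is allowed. Valuations of $K(x,y)$ are real valued and trivial on $K$. Put $(f_*w)(\phi)=w(\phi\circ f)$.

For a divisor $D$ over $K$, let $w(D)$ be the value of $w$ on a local equation of $D$ at the center of $w$. Then
$$w(D(Q_1,\dots,Q_r))=\max\{0,-w(Q_1),\dots,-w(Q_r)\},\qquad (f_*w)(D)=w(f^*D).$$
Put $|w|=w(L)$. If $|w|=0$, then $w$ is nonnegative on polynomials and vanishes on divisors at infinity.

**Lemma 2.2.** *Pairwise non-proportional valuations $w_1,\dots,w_s$ of $K(x,y)$ with $|w_i|>0$ are linearly independent as functionals on the divisors at infinity over $K$.*

*Proof.* Normalize so that $|w_i|=1$. Rational combinations of polar divisors give a $\mathbb Q$-vector space of functions on $\{w_1,\dots,w_s\}$. It contains $1$. It is stable under $\max$, because sums and maxima of polar divisors are polar. It separates points, because $w_i(D(x^NQ,y^NQ))=N-w_i(Q)$ for large $N$.

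Hence for $j\ne i$ it contains a function $\varphi_j$ with $\varphi_j(w_i)>0>\varphi_j(w_j)$. The function $\max\{0,\min_{j\neq i}\varphi_j\}$ is nonzero exactly at $w_i$. ∎

The extension $K(x,y)/f^*K(x,y)$ has degree $\lambda_2$. Let $n(w')$ be its local degree at $w'$. The residue characteristic is zero, so by Ostrowski's theorem $n(w')$ is the product of the ramification index and the residue degree. For every nontrivial $w$ and every polar divisor $D$,
$$\sum_{f_*w'=w}n(w')=\lambda_2,\qquad w(f_*D)=\sum_{f_*w'=w}n(w')\,w'(D).\tag{2.2}$$
Here the divisor $f_*D$ is defined as follows. If $D=D(Q_1,\dots,Q_r)$, let $a_I\circ f$ be the coefficients of the norm of $T_0+\sum Q_iT_i$, and set $w(f_*D)=-\min_Iw(a_I)$. Gauss's lemma gives the second formula in (2.2). For divisorial $w$, this is the usual formula for pushing forward Weil divisors. So the notation agrees with the operator $f_*$ on classes.

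### 2.4. Results used

The first four results are stated over $\mathbb C$ in the sources. As in [JW], we use their algebraic assertions over $k$.

**(F1)** [BFJ, §3]. If $\lambda_2<\lambda^2$, there are nef classes $\theta^*,\theta_*\in\mathcal H$ with $\theta^*\cdot L=\theta_*\cdot L=1$, $(\theta^*)^2=0$ and $\theta^*\cdot\theta_*>0$, such that, uniformly for $a$ in bounded sets,
$$\lambda^{-m}f^{m*}a\to\frac{a\cdot\theta_*}{\theta^*\cdot\theta_*}\,\theta^*,\qquad \lambda^{-m}f^m_*a\to\frac{a\cdot\theta^*}{\theta^*\cdot\theta_*}\,\theta_*.$$
In particular $f^*\theta^*=\lambda\theta^*$, $f_*\theta^*=\mu\theta^*$ and $f_*\theta_*=\lambda\theta_*$.

**(F2)** [FJ2, §1.3, Propositions 2.3 and 2.5, Appendix A]. If $\lambda_2<\lambda^2$, there is a valuation $\nu$ of $k(x,y)$ with $|\nu|=1$ and $f_*\nu=\lambda\nu$. There is a class $Z_\nu$, in the closure of the divisors at infinity, with $Z_\nu\cdot D=\nu(D)$ for all $D$ at infinity. The number $\lambda$ is an algebraic integer of degree at most $2$. If $\lambda$ is irrational, then so is $Z_\nu^2$, the skewness of $\nu$.

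**(F3)** [FJ2, Theorem 3.1]. If $\lambda_2<\lambda^2$ and $\nu$ is not divisorial, then $f$ has a superattracting fixed point on the boundary of a blowup of $\mathbb P^2_{\mathbb C}$ at infinity. In suitable local coordinates, one of the following holds:

* the boundary is $\{z_1=0\}$, and $z_1\circ f=z_1^\lambda$;
* the boundary is $\{z_1z_2=0\}$, and $f$ is monomial with a nonnegative matrix of spectral radius $\lambda$.

**(F4)** [FJ2, Theorem C]. Suppose $\lambda_2=\lambda^2$. If $l=0$, then $f$ extends to an endomorphism of a projective compactification with at most quotient singularities. If $l=1$, then $f$ is polynomially conjugate to $(p(x),\,A(x)y^\lambda+\text{lower terms in }y)$, with $\deg p=\lambda$ and $\deg A\ge1$.

**(F5)** [X1]. For every curve $C$, the set $\{n:P_n\in C\}$ is a finite union of points and arithmetic progressions. Consequently a Zariski dense orbit is *generic*: it meets each curve finitely often.

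We record two consequences when $\lambda_2<\lambda^2$. Letting $m\to\infty$ in $\nu(D)=\lambda^{-m}Z_\nu\cdot f^{m*}D$, and normalizing with $D=L$, gives
$$\theta_*\cdot D=\nu(D)\quad\text{for all }D\text{ at infinity}.\tag{2.3}$$
If $\lambda$ is irrational with conjugate $\lambda'$, then the value group $\Gamma$ of $\nu$ has rational rank two. So $\Gamma\cong\mathbb Z^2$ by Abhyankar's theorem, and (2.2) gives
$$|\lambda\lambda'|=[\Gamma:\lambda\Gamma]\le\lambda_2,\qquad\text{hence } |\lambda'|<\lambda.\tag{2.4}$$

## 3. Limits of a dense orbit

In §§3–5 the orbit of $P$ is Zariski dense, hence generic. By Northcott's theorem, $h_n\to\infty$.

Choose Weil heights $h_D$ depending linearly on $D\in\mathcal C$, with $h_L=h$, and put
$$\gamma_n(D)=h_D(P_n)/h_n.$$
For each $D$ this is defined for large $n$. We extend it linearly by choosing the missing values arbitrarily on a basis.

By genericity, $h_D(P_n)$ is bounded below when $D$ is effective. Since $CL\pm D$ are effective classes for large $C$, each sequence $\gamma_n(D)$ is bounded. So $(\gamma_n)$ is relatively compact in the metrizable space $\operatorname{Hom}(\mathcal C,\mathbb R)$, with the topology of pointwise convergence. Let $\Omega$ be its compact set of limit points.

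On each model $X$, an element $\gamma\in\Omega$ is represented by a nef class $\gamma_X$, and $\|\gamma_X\|^2=2-\gamma_X^2\le2$. Therefore
$$\gamma\in\mathcal H,\qquad\gamma\cdot L=1,\qquad\gamma^2\ge0,\qquad\|\gamma\|^2\le2.$$
Since $(f^{j*}L)^2>0$, (2.1) gives $\gamma\cdot f^{j*}L>0$. By functoriality, $h_D(P_{n+j})=h_{f^{j*}D}(P_n)+O(1)$. Hence, if $\gamma_n\to\gamma$ along a subsequence, then along that subsequence
$$\frac{h_{n+j}}{h_n}\to\gamma\cdot f^{j*}L,\qquad \gamma_{n+j}\to T^j\gamma:=\frac{f_*^j\gamma}{f_*^j\gamma\cdot L}.\tag{3.1}$$

The next proposition refines the surface case of [M].

**Proposition 3.1.** *Suppose $\lambda_2<\lambda^2$. Then either $\gamma_n\to\theta_*$ and $h_{n+1}/h_n\to\lambda$, or $\gamma_n\to\theta^*$ and $h_{n+1}/h_n\to\mu$.*

*Proof.* Suppose $\Omega\ne\{\theta^*\}$. By (2.1), $\gamma\cdot\theta^*>0$ for $\gamma\in\Omega\setminus\{\theta^*\}$. By (F1), $T^j\gamma\to\theta_*$ for such $\gamma$, so $\theta_*\in\Omega$.

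Let $W$ be any closed neighborhood of $\theta_*$ not containing $\theta^*$. As $\Omega$ is bounded in $\mathcal H$, the function $\gamma\mapsto\gamma\cdot\theta^*$ is continuous on $\Omega$. It therefore has a positive minimum on $W\cap\Omega$. By (F1), there is $J\geq 1$ such that $T^J$ and $T^{J+1}$ map $W\cap\Omega$ into the interior of $W$.

By compactness and (3.1), for all large $n$, $\gamma_n\in W$ implies $\gamma_{n+J},\gamma_{n+J+1}\in W$. We have $\gamma_n\in W$ infinitely often, and every large integer is a sum of copies of $J$ and $J+1$. So $\gamma_n\in W$ for all large $n$. Thus $\gamma_n\to\theta_*$.

The limits of $h_{n+1}/h_n$ follow from (3.1). ∎

We now use integrality. For $\phi\in k(x,y)^*$ and large $n$, the number $\phi(P_n)$ is nonzero, lies in a fixed number field, and has height $O(h_n)$. By Liouville's inequality and a diagonal argument, every subsequence has a further subsequence along which $\gamma_n$ tends to some $\gamma$ and all the limits
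$$w_v(\phi)=\lim\frac{-\log|\phi(P_n)|_v}{h_n}\qquad(v\in S,\ \phi\in k(x,y)^*)$$
exist and are finite. Each $w_v$ is a valuation.

For a fixed polar divisor over $K$, the places outside $S$ contribute $O(1)$ to the height of $P_n$. Hence
$$\gamma\cdot D=\sum_{v\in S}n_vw_v(D)\quad\text{for all }D\text{ at infinity over }K.\tag{3.2}$$
Similarly, the product formula gives
$$\sum_{v\in S}n_vw_v(Q)\le0\quad\text{for all nonzero }Q\in K[x,y].\tag{3.3}$$

## 4. Orbits converging to $\theta_*$

**Theorem 4.1.** *If $\lambda_2<\lambda^2$ and $\gamma_n\to\theta_*$, then $\lambda^{-n}h_n$ converges to a positive number.*

Fix $v\in S$ and $\eta>0$. Write $|\cdot|=|\cdot|_v$ and $t_i=\tau_v(P_i)$. Call an index $i$ *heavy* if $t_i\ge\eta h_i$.

A limit valuation $w_v$ taken along heavy indices has $w_v(L)\ge\eta$. By (2.3), (3.2) and Lemma 2.2, it is proportional to $\nu$ on $K(x,y)$. The same argument applies to every finite extension of $K$. So for every $\phi\in k(x,y)^*$,
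$$-\log|\phi(P_i)|=(\nu(\phi)+o(1))\,t_i\quad\text{as }i\to\infty\text{ through heavy indices}.\tag{4.1}$$
In particular $t_{i+1}/t_i\to\lambda$ through heavy indices. We need a summable error term.

**Proposition 4.2.** *There is $\ell_0$ with the following property. If $\ell\ge\ell_0$, $n-\ell\ge\ell_0$, and all indices in $[n-\ell,n]$ are heavy, then*
$$|t_{n+1}-\lambda t_n|\le\ell^{-2}t_n.$$

*Proof of Theorem 4.1 from the proposition.* By Lemma 2.1 there is $C_0\ge1$ with $h_{n+j}\le C_0\lambda^jh_n$ for all large $n$ and all $j\ge0$.

Suppose $\limsup t_n/h_n>\eta_0>0$. Take $\eta=\eta_0/(2C_0)$, and put $\varepsilon_i=|t_{i+1}/(\lambda t_i)-1|$. Increase $\ell_0$ so that $\sum_{\ell\ge\ell_0}\ell^{-2}\le1/4$. Choose a large $N\ge\ell_0$ with $t_N\ge\eta_0h_N$, such that $\varepsilon_i\le1/(4\ell_0)$ for all heavy $i\ge N$.

If $N,\dots,n$ are heavy, then $\sum_{i=N}^n\varepsilon_i\le1/2$ by the proposition. Hence
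$$t_{n+1}\ge\tfrac12\lambda^{n+1-N}t_N\ge\eta h_{n+1}.$$
By induction all $i\ge N$ are heavy, and $\sum_{i\ge N}\varepsilon_i\le1/2$. So $\lambda^{-n}t_n$ has a positive limit.

This applies to at least one place of $S$. At any place to which it does not apply, $t_n=o(h_n)=o(\lambda^n)$. Sum over $S$. ∎

We prove Proposition 4.2 by contradiction. Take a sequence of pairs $(n,\ell)$ with $\ell\to\infty$ and $n-\ell\to\infty$, such that all indices in $[n-\ell,n]$ are heavy and
$$|t_{n+1}-\lambda t_n|>\ell^{-2}t_n.\tag{4.2}$$
All assertions below hold far enough along this sequence. We have $t_{i+1}/t_i\to\lambda$ uniformly for $i\in[n-\ell,n]$. In particular
$$t_{n-j}\ge\lambda^{\ell/3}\qquad(0\le j\le\ell/2).\tag{4.3}$$
By symmetry we may assume $\nu(x)=-1\le\nu(y)$.

### 4.1. The case where $\nu$ is not divisorial

The residue field of $\nu$ is $k$. So if $\nu(\phi)=0$, then $\nu(\phi-c)>0$ for some $c\in k^*$, and $\phi(P_i)\to c$ through heavy indices by (4.1). In particular $t_{i+j}=\log|x(P_{i+j})|+O(1)$ for heavy $i$ and $j=0,1,2$. Put $\Delta_i=t_{i+1}-\lambda t_i$.

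If $\lambda\in\mathbb Z$, take $\phi=(x\circ f)/x^\lambda$. Then $\Delta_n=O(1)$, contradicting (4.2) and (4.3).

Otherwise take $\phi=(x\circ f^2)(x\circ f)^{-(\lambda+\lambda')}x^{\lambda\lambda'}$. This gives $\Delta_{i+1}=\lambda'\Delta_i+O(1)$ for heavy $i$. By (2.4) we can fix $\rho$ with $\max\{1,|\lambda'|\}<\rho<\lambda$. Then $\Delta_n=O(\rho^\ell t_{n-\ell})$, whereas $t_n=\lambda^{\ell+o(\ell)}t_{n-\ell}$. This contradicts (4.2).

### 4.2. The divisorial case: a chain of good approximations

Every model is covered by affine planes. So the standard chart of a blowup gives functions $z,u$ with $k(x,y)=k(z,u)$ and $\nu=\operatorname{ord}_z/b$, for an integer $b\ge1$. Here $\lambda\in\mathbb Z$, and
$$\operatorname{ord}_z(z\circ f)=\lambda,\qquad u\circ f\equiv g(u)\pmod z,$$
for a rational function $g$ of degree $e\ge1$. By (2.2), $e\lambda\le\lambda_2$. Hence $e<\lambda$.

Let $\Psi$ be the set consisting of $(x\circ f)/x^\lambda$, its inverse, $y/x$, and $(y/x)\circ f$. These functions have nonnegative order in $z$. Choose a finite set $B\subset\mathbb P^1(k)$, containing $\infty$, such that for every $\beta\notin B$:

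* $(z\circ f)/z^\lambda$ and $z^bx$ are regular and nonzero at $(z,u)=(0,\beta)$;
* $u\circ f$, $z^by$ and the functions in $\Psi$ are regular at $(0,\beta)$;
* $g$ is unramified at $\beta$.

Enlarge $K$ so that $z$, $u$ and the points of $B$ are defined over it. Put $z_i=z(P_i)$ and $u_i=u(P_i)$. By genericity, $(z,u)$ is a local isomorphism at $P_i$ for large $i$. Let $\operatorname{dist}$ be the $v$-adic chordal metric on $\mathbb P^1(k)$.

We have $|t_{n+1}-\lambda t_n|\le\lambda\sum_{\psi\in\Psi}\log^+|\psi(P_n)|$. By (4.1), $\psi(P_n)-\psi(0,u_n)\to0$. The poles of $\psi(0,u)$ lie in $B$. So (4.2) and (4.3) give a point $\beta_0\in B$ with
$$-\log\operatorname{dist}(u_n,\beta_0)\gg\ell^{-2}t_n.$$

For $1\le j\le\ell/2$, let $\beta_j$ be a point of $g^{-1}(\beta_{j-1})$ nearest to $u_{n-j}$. For $0\le j\le \ell/2$ put
$$\rho_j=-t_{n-j}^{-1}\log\operatorname{dist}(u_{n-j},\beta_j)\in[0,\infty].$$
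Factoring the binary form that defines $g^{-1}(\beta)$ gives the standard inequality
$$\operatorname{dist}(a,g^{-1}(\beta))^e\le C\operatorname{dist}(g(a),\beta),$$
with $C$ independent of $a$ and $\beta$. Also (4.1) gives $\operatorname{dist}(u_{i+1},g(u_i))\le\exp(-t_i/2b)$ for large heavy $i$. With (4.3), we obtain
$$e\rho_j\ge\min\Big\{\frac1{2b},\,(\lambda-o(1))\rho_{j-1}\Big\}-O(\lambda^{-\ell/3}).$$

Fix $1<\kappa<\lambda/e$, and put $c=1/(3be)$. Since $\rho_0\gg\ell^{-2}$, induction gives $\rho_j\ge\min\{c,\kappa\rho_{j-1}\}$. So for $m=\lceil C_1\log\ell\rceil$, with a suitable constant $C_1>0$,
$$\operatorname{dist}(u_{n-j},\beta_j)\le\exp(-ct_{n-j})\qquad(m\le j\le\ell/2).\tag{4.4}$$
On the other hand, (4.1) gives $-\log\operatorname{dist}(u_i,a)=o(t_i)$ for each fixed $a\in\mathbb P^1(k)$. Therefore:
$$\text{the points }\beta_j,\ m\le j\le\ell/2,\text{ eventually avoid any fixed finite set, in particular }B.\tag{4.5}$$

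Put $d_j=[K(\beta_j):K]\le e^j$. Since $e\,h(\beta_j)\le h(\beta_{j-1})+O(1)$, we have $h(\beta_j)=O(1)$ if $e\ge2$, and $h(\beta_j)=O(j)$ if $e=1$.

Call a positive quantity *small* if it is at most $\ell^{O(1)}$. Call an algebraic number, or a polynomial over $K$, small if its degree and logarithmic height are small. The height of a polynomial means the affine height of its coefficient vector. We use the following standard estimates; see [BG, Chapter 1].

* Products, compositions, derivatives and resultants of small polynomials are small. So are their suitably scaled factors, by Gelfond's lemma, and the roots of nonzero small polynomials in one variable.
* By Cramer's rule, a homogeneous linear system of small size with small coefficients has a basis of solutions of small height.

By Lemma 2.1, for $i=O(m)$ the map $f^i$ is given in the coordinates $(z,u)$ by quotients of small polynomials. By (4.3), small quantities are $o(t_{n-j})$ for $j\le\ell/2$.

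For $m\le j=O(m)$, put $p_j=(z_{n-j},u_{n-j})\in K^2$. Since the index $n-j$ is heavy, (4.1) gives $h(p_j)\asymp h(z_{n-j})\asymp t_{n-j}$. The number $\beta_j$ is small, so $\log^+|\beta_j|$ is small by Liouville's inequality. Hence (4.1) and (4.4) give
$$|z_{n-j}|,\ |u_{n-j}-\beta_j|\le\exp(-ct_{n-j}/2).$$
It follows that for small polynomials $G\in K[z,u]$,
$$\log^+|G(p_j)|\le\ell^{O(1)},\qquad |G(p_j)-G(0,\beta_j)|\le\exp(-ct_{n-j}/3).\tag{4.6}$$

### 4.3. The subcase $e\ge2$

Fix an integer $R\ge2$ with $\lambda^{R-1}>e^{R+1}$.

**Claim.** *For $j\in\{Rm,R^2m\}$, the point $p_j$ lies on a geometrically irreducible curve $C_j=\{Q_j=0\}$, where $Q_j\in K[z,u]$ is small and has degree $O(d_j)$. This curve contains all $K$-conjugates of $(0,\beta_j)$.*

*Proof.* Let $M_i$ be the minimal polynomial of $\beta_i$ over $K$; it is small for $i=O(m)$. Write
$$M_m(u\circ f^{j-m})=A/A'$$
with small coprime $A,A'\in K[z,u]$. By (4.5), $f^{j-m}$ is regular at $(0,\beta_j)$, and $g^{j-m}$ is unramified at $\beta_j$. So $A'(0,\beta_j)\ne0$, and $A(0,u)$ has a simple zero at $\beta_j$. Thus $z$ and $A$ are local coordinates at every conjugate of $(0,\beta_j)$.

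Let $a$ be a large fixed integer, and put $N=a^2d_j$. By the last observation, the ideal $(A,z^N,M_j(u)^N)$ has colength at most $Nd_j=a^2d_j^2$. It therefore contains a nonzero polynomial
$$Q=G_1A+G_2z^N+G_3M_j^N\qquad\text{with }\deg Q\le2ad_j.$$
Reducing $G_1$ modulo $z^N$ and $M_j^N$, and then using division with remainder, we may take the $G_i$ of small degree. The displayed identity is then a linear system of small size in the coefficients of $Q$ and the $G_i$. Some vector in a small basis of its solutions has $Q\ne0$. So we may take $Q$ and the $G_i$ small.

By the choice of $R$,
$$t_{n-m}/t_{n-j}=\lambda^{(j-m)(1+o(1))}\ge a^2e^j\ge N.$$
Also $A(p_j)=A'(p_j)M_m(u_{n-m})$. Applying (4.6) at the indices $m$ and $j$ gives
$$\log|Q(p_j)|\le-\tfrac c3\,a^2d_jt_{n-j}+\ell^{O(1)}.$$
But $Q(p_j)\in K$ has height at most $C_2\,ad_jt_{n-j}+\ell^{O(1)}$, with $C_2$ independent of $a$. For $a$ large enough, Liouville's inequality forces $Q(p_j)=0$. Let $Q_j$ be a small $K$-irreducible factor of $Q$ vanishing at $p_j$.

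We note that
$$\text{two coprime small polynomials cannot both vanish at }p_j.\tag{4.7}$$
Otherwise, eliminating $u$ would show that $h(z_{n-j})$ is small, contradicting (4.3).

Apply (4.7) to $Q_j$ and a nonzero partial derivative of $Q_j$. It shows that $p_j$ is a smooth $K$-point of $C_j$, so $C_j$ is geometrically irreducible. Finally, $Q_j(0,\beta_j)$ is a small algebraic number of absolute value at most $\exp(-ct_{n-j}/3)$, by (4.6). It is zero by Liouville's inequality. ∎

Now put $j=Rm$, $j'=Rj$ and $i=j'-j$. The numerator of $Q_j\circ f^i$ is small and vanishes at $p_{j'}$. By (4.7) it is divisible by $Q_{j'}$. So $f^i$ induces a rational map $C_{j'}\dashrightarrow C_j$. This map is nonconstant, since it sends $p_{j'}$ to $p_j$ and $(0,\beta_{j'})$ to $(0,\beta_j)$. Let $\varphi:\tilde C_{j'}\to\tilde C_j$ be the induced morphism of smooth projective curves, and let $\delta$ be its degree.

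The function $z\circ\varphi$ vanishes to order at least $\lambda^i$ above each of the $d_{j'}$ conjugates of $(0,\beta_{j'})$. The function $z$ has degree $O(d_j)$ on $\tilde C_j$. Therefore
$$\lambda^id_{j'}\ll\delta d_j.\tag{4.8}$$

Let $\Sigma_j\subset\tilde C_j$ be the set of points where $x$ or $y$ has a pole. It contains a point above each conjugate of $(0,\beta_j)$. The heights $h(\beta_j)$ are bounded, so (4.5) and Northcott's theorem give $d_j\to\infty$. Thus $\#\Sigma_j\ge3$.

Since $f$ is polynomial, $\varphi^{-1}(\Sigma_j)\subset\Sigma_{j'}$. The Riemann–Hurwitz formula gives
$$\delta\le\delta\big(2\operatorname{genus}(\tilde C_j)-2+\#\Sigma_j\big)\le2\operatorname{genus}(\tilde C_{j'})-2+\#\Sigma_{j'}\ll d_{j'}^2.$$
Combining this with (4.8),
$$\lambda^{(R-1)j}\ll d_jd_{j'}\le e^{(R+1)j}.$$
As $j\to\infty$, this contradicts the choice of $R$.

### 4.4. The subcase $e=1$

Now $g\in\mathrm{PGL}_2(K)$ and $\beta_j=g^{-j}(\beta_0)$. Put $U_r=g^{-r}(u\circ f^r)\in K(z,u)$. Then $U_r\equiv u\pmod z$ and $U_{r+1}=g^{-1}(U_r\circ f)$.

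Pullback by $f$ multiplies $\operatorname{ord}_z$ by $\lambda$. So $\operatorname{ord}_z(U_{r+1}-U_r)\ge\lambda^r$ by induction, and $f^*$ extends continuously to $K(u)((z))$. Hence $U_r$ converges to a series $U\in K(u)[[z]]$ satisfying
$$U\equiv u\pmod z,\qquad f^*U=g(U).$$

Put $j=2m$, $p=p_j$, $\beta=\beta_j\in K$ and $t=t_{n-j}$. We claim that for every fixed $Q\in K[z,u,T]$,
$$-t^{-1}\log|Q(p,\beta)|\ \longrightarrow\ b^{-1}\operatorname{ord}_zQ(z,u,U)\in[0,\infty].\tag{4.9}$$
To see this, fix $r$. Apply the Lipschitz map $g^{-r}$ to (4.4) at the index $j-r$. This gives $|U_r(p)-\beta|\le\exp(-c\lambda^rt/2)$, and so
$$|Q(p,\beta)-Q(p,U_r(p))|\le\exp(-c\lambda^rt/3).$$
Apply (4.1) to the rational function $Q(z,u,U_r)$, if it is nonzero, and let $r\to\infty$. This proves (4.9).

The ring $K(u)[[z]]/(z^N)$ has dimension $N$ over its subfield $K(U)$. So for each $d$ there is a nonzero $Q\in K[z,u,T]$, of degree at most $d$ in $(z,u)$, with
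$$\operatorname{ord}_zQ(z,u,U)\ge d^2/2.$$
The number $Q(p,\beta)\in K$ has height at most $C_3dt+o(t)$, with $C_3$ independent of $d$. For large fixed $d$, (4.9) and Liouville's inequality force $Q(p,\beta)=0$ eventually. By (4.9) again, $Q(z,u,U)=0$. So $U$ is algebraic over $K(z,u)=K(x,y)$.

Let $\Pi(T)\in K(x,y)[T]$ be the monic minimal polynomial of $U$. For a general point $P'$, let $\mathcal R(P')$ be the set of roots of $\Pi$ specialized at $P'$. Clear the denominators of $\Pi$, and apply (4.9) and Liouville's inequality once more. This gives $\beta\in\mathcal R(P_{n-j})$.

The polynomial $f^*\Pi$ vanishes at $g(U)$, which has the same degree as $U$ over $K(x,y)$. So $f^*\Pi$ is the minimal polynomial of $g(U)$. Hence $\mathcal R(f(P'))=g(\mathcal R(P'))$ for all $P'$ in a dense open set. By genericity, this set contains all $P_i$ with $i\ge n-j$. It follows that
$$\beta_0=g^j(\beta)\in\mathcal R(P_n).$$
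So $\beta_0\ne\infty$, and the rational function $\Pi(\beta_0)$ vanishes at $P_n$. This function is nonzero, because $\Pi$ is irreducible and $U$ is nonconstant. Since $\beta_0$ lies in the finite set $B$, this contradicts genericity.

This completes the proofs of Proposition 4.2 and Theorem 4.1. ∎

## 5. Orbits converging to $\theta^*$

**Theorem 5.1.** *If $\lambda_2<\lambda^2$ and $\gamma_n\to\theta^*$, then $f$ is exceptional.*

*Proof.* Write $\theta=\theta^*$. Since $h_{n+1}/h_n\to\mu$ and $h_n\to\infty$, we have
$$1\le\mu<\lambda,\qquad h_n=o(\lambda^n).$$

**Step 1: $\theta$ is a finite sum of valuations.** In (3.2), discard the terms with $|w_v|=0$, restrict the others to $K(x,y)$, and collect proportional terms. We obtain pairwise non-proportional valuations $w_1,\dots,w_s$ of $K(x,y)$, with $|w_i|>0$ and $s\geq1$, such that $\theta\cdot D=\sum w_i(D)$ for all $D$ at infinity over $K$.

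The discarded valuations are nonnegative on polynomials. So (3.3) gives
$$\deg_\theta Q:=-\sum_iw_i(Q)\ge0\qquad(0\ne Q\in K[x,y]).$$

Since $f_*\theta=\mu\theta$, Lemma 2.2 shows that $f_*w_i=\mu w_{\pi(i)}$ for a permutation $\pi$. If an iterate of $f$ is exceptional, then so is $f$: finiteness of $f^r$ implies that of $f$, and $\lambda^r\in\mathbb Z$ implies $\lambda\in\mathbb Z$ by (2.4). We may therefore replace $f$ by an iterate and assume
$$f_*w_i=\mu w_i\quad\text{for all }i.$$
This gives condition (c).

For every divisor $D$ over $K$, on any model, we have
$$\theta\cdot D=\sum_iw_i(D)+\sum_Q(\deg_\theta Q)\operatorname{ord}_Q(D),\tag{5.1}$$
where $Q$ runs over the irreducible polynomials of $K[x,y]$ up to scalars. Indeed, the two sides agree on divisors at infinity, and both vanish on principal divisors. Both also vanish on exceptional divisors over points of $\mathbb A^2$, because $\theta=\lim f^{m*}L/\deg f^m$ is a limit of divisors at infinity. These three kinds of divisors span all divisors.

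**Step 2: total invariance.** Let $D$ be a polar divisor over $K$. Apply (5.1) and (2.2) to the identity $\lambda\,\theta\cdot D=\theta\cdot f_*D$. This gives
$$\lambda\sum_iw_i(D)=\sum_i\sum_{f_*w'=w_i}n(w')w'(D)+\sum_Q(\deg_\theta Q)\sum_{f_*w'=\operatorname{ord}_Q}n(w')w'(D).$$
Call $Q$ *asymptotic* if $f_*w'=\operatorname{ord}_Q$ for some $w'$ with $|w'|>0$. This means that $\operatorname{ord}_Q(f_*L)>0$, so there are finitely many such $Q$. Only these contribute to the last sum.

All coefficients on the right are nonnegative. By Lemma 2.2, each $w'$ with $|w'|>0$ and positive coefficient is proportional to some $w_j$. Since $f_*w_j=\mu w_j$, it follows that
$$\deg_\theta Q=0\quad\text{for every asymptotic }Q.\tag{5.2}$$
Also, $f_*w'=w_i$ forces $|w'|>0$, hence $w'=w_i/\mu$. So the local degree at $w_i$ is $\lambda_2$.

Let $\Gamma_i$ be the value group of $w_i$; it has rational rank at most $2$. If $w_i$ is not divisorial, its residue field is algebraic over $K$. Every $K$-endomorphism of such a field is surjective, so the residue degree is $1$. Therefore
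$$[\Gamma_i:\mu\Gamma_i]=\lambda_2\quad\text{if }w_i\text{ is not divisorial}.\tag{5.3}$$

**Step 3: $\mu$ is not an integer.** Suppose $\mu\in\mathbb Z$. Then $\lambda$ is rational, hence an integer. Since $[\Gamma_i:\mu\Gamma_i]\le\mu^2<\lambda_2$, all the $w_i$ are divisorial by (5.3).

Let $X$ be a blowup of $\mathbb P^2$ at infinity, defined over $K$, on which the $w_i$ are given by divisors. By (5.1) and the Galois invariance of $\theta$, the class $\theta$ is orthogonal to all divisors exceptional over $X$. So $\theta\in\operatorname{Pic}(X)_{\mathbb R}$.

By (F1), $\theta$ spans the space $\{D\in\operatorname{Pic}(X)_{\mathbb R}:f^*D=\lambda D\text{ in }\mathcal C\}$, which is defined over $\mathbb Q$. Also $\theta$ is a limit of effective divisors at infinity, and the boundary components form a basis of $\operatorname{Pic}(X)$. Hence a positive multiple of $\theta$ is the class of an effective integral divisor $\Theta$ at infinity on $X$. It is nef, $\Theta^2=0$, and $f^*\Theta=\lambda\Theta$ as divisors.

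Choose $m$ such that $\lambda^m$ exceeds every coefficient of $\Theta$. Blow up $X$ at infinity to resolve $f^m$ to a morphism $F:X'\to X$. Let $\Theta'$ be the pullback of $\Theta$ by the blowup. Then $F^*\Theta=\lambda^m\Theta'$, and so $F^*\Theta_{\rm red}\ge\Theta'$. Thus $F$ maps the scheme $\Theta'$ into the reduced curve $\Theta_{\rm red}$.

Since $\Theta$ is nef and $\Theta^2=0$, the bundle $\mathcal O(\Theta)$ has degree zero on each component of $\Theta$. The boundary is a normal crossing tree of smooth rational curves. So $\mathcal O(\Theta)$ is trivial on $\Theta_{\rm red}$. Likewise $\mathcal N=\mathcal O(\Theta')|_{\Theta'}$ is trivial on $\Theta'_{\rm red}$. Moreover $\mathcal N^{\lambda^m}=F^*\mathcal O(\Theta)|_{\Theta'}$ is trivial, by the previous paragraph.

Let $\mathcal I$ be the nilradical of $\mathcal O_{\Theta'}$. The logarithm identifies $1+\mathcal I$ with $\mathcal I$, and global units on $\Theta'_{\rm red}$ lift to $\Theta'$. So the kernel of $\operatorname{Pic}\Theta'\to\operatorname{Pic}\Theta'_{\rm red}$ is the $k$-vector space $H^1(\Theta',\mathcal I)$, which is torsion free. Hence $\mathcal N$ is trivial.

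Since $H^1(X',\mathcal O)=0$, a nowhere vanishing section of $\mathcal N$ lifts to a section of $\mathcal O_{X'}(\Theta')$. This section is a nonconstant polynomial $Q$ with $D(Q)=\Theta'$. Consequently
$$h(Q(P_{n+1}))=\lambda\,h(Q(P_n))+O(1).$$
As $h(Q(P_n))=O(h_n)=o(\lambda^n)$, the sequence $h(Q(P_n))$ is bounded. By Northcott's theorem, $Q(P_n)$ takes finitely many values. This contradicts density of the orbit.

Thus $\mu\notin\mathbb Z$. Since $\mu\Gamma_i\subset\Gamma_i$, no $w_i$ is divisorial, and (5.3) applies. If $\mu$ is irrational, then $\Gamma_1\cong\mathbb Z^2$ by Abhyankar's theorem. In that case $\mu$ is a quadratic integer, and by (5.3) its conjugate $\mu'$ satisfies
$$|\mu\mu'|=\lambda_2,\qquad|\mu'|=\lambda.\tag{5.4}$$

**Step 4: $f$ is finite.** We show that $\deg_\theta Q>0$ for every irreducible $Q$. Suppose $\deg_\theta Q=0$. Then $\deg_\theta(Q\circ f^j)=\mu^j\deg_\theta Q=0$. So $\deg_\theta$ vanishes on every irreducible factor of $Q\circ f^j$.

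Let $\sum a_jT^j\in\mathbb Z[T]$ be the primitive minimal polynomial of $\mu$, and put
$$\phi=\prod_j(Q\circ f^j)^{a_j}.$$
Then $w_i(\phi)=0$ for all $i$.

Suppose $\phi$ is nonconstant. Let $D=\phi^*(\infty)$ on a model where $\phi$ is a morphism. Then $D^2=0$ and $D\cdot L>0$, and $\theta\cdot D=0$ by (5.1). By (2.1), the class of $D$ is proportional to $\theta$. Hence
$$\mu^m(D\cdot L)=D\cdot f^{m*}L\in\mathbb Z\quad\text{for all }m.$$
This forces $\mu\in\mathbb Z$, which is false. So $\phi$ is constant.

If $\mu=p/q$ in lowest terms, then $(Q\circ f)^q$ is a scalar multiple of $Q^p$. This is impossible, since $Q$ is irreducible and $q>1$.

If $\mu$ is irrational, put $r_n=Q(P_{n+1})/Q(P_n)\in K^*$ for large $n$. Since $\phi$ is constant,
$$r_{n+2}=r_{n+1}^{\mu+\mu'}\,r_n^{-\mu\mu'}.$$
So the $r_n$ lie in the group $\Lambda$ of $S'$-units, for some finite set $S'$. Let $\chi:\Lambda\to\mathbb Z$ be any homomorphism. Then $\chi(r_n)=\xi\mu^n+\xi'\mu'^n$, with $\xi,\xi'$ conjugate in $\mathbb Q(\mu)$. By Dirichlet's unit theorem,
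$$|\chi(r_n)|\ll h(r_n)=o(\lambda^n).$$
By (5.4) this gives $\xi'=0$, and hence $\xi=0$. So the $r_n$ are roots of unity in $K$. Then $Q(P_n)$ takes finitely many values, contradicting density.

By (5.2), there are therefore no asymptotic polynomials. So every valuation lying over some $\operatorname{ord}_Q$ is nonnegative on $K[x,y]$. The characteristic polynomials of $x$ and $y$ over $f^*K(x,y)$ then have coefficients in $f^*K[x,y]$. Thus $f$ is finite, which is condition (a).

**Step 5: $\mu$ is rational.** Suppose not. By (5.4), $\lambda$ is irrational and $|\lambda\lambda'|=\lambda_2$. By (2.4), the ramification index at $\nu$ is $\lambda_2$. So $\nu/\lambda$ is the only valuation whose push-forward is $\nu$.

Since $f$ is finite, $f_*$ preserves divisors at infinity. By (2.2) and (2.3),
$$\theta_*\cdot f_*D=\nu(f_*D)=\mu\,\nu(D)=\mu\,\theta_*\cdot D$$
for all $D$ at infinity. Also $\theta_*=\lim f_*^mL/\deg f^m$ is a limit of divisors at infinity, so $\theta_*=Z_\nu$ by (2.3). Letting $D\to\theta_*$ gives $\lambda Z_\nu^2=\mu Z_\nu^2$, so $Z_\nu^2=0$. This contradicts the irrationality of $Z_\nu^2$ in (F2).

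**Step 6: the numerical condition.** Write $\mu=p/q$ in lowest terms, with $q>1$. As $\mu$ is not an algebraic integer, $\Gamma_1$ is not finitely generated. So it has rational rank one, by Abhyankar's theorem.

The inclusion $\mu\Gamma_1\subset\Gamma_1$ and Bézout's identity give $q\Gamma_1=\Gamma_1$. By (5.3),
$$\lambda_2=[\Gamma_1:p\Gamma_1]\le p.$$
On the other hand, $\lambda=\lambda_2q/p$ is a rational algebraic integer, so $p$ divides $\lambda_2$. Hence $\lambda_2=p$ and $\lambda=q$. Since $1\le\mu<\lambda$ and $\mu\ne1$, condition (b) holds. ∎

## 6. Proofs of the main theorems

### Proof of Theorem A

Finiteness of $\hat h$ is Lemma 2.1. Assume $\lambda_2<\lambda^2$.

*Dense orbits.* By Proposition 3.1 and Theorem 4.1, either $\lambda^{-n}h_n$ has a positive limit, or $h_{n+1}/h_n\to\mu$. In the second case $\lambda^{-n}h_n\to0$ and $\alpha(P)=\mu<\min\{\lambda,\lambda_2\}$.

*Non-dense orbits.* Finite orbits satisfy alternative 2. If the orbit is infinite and not dense, then some $P_{n_0}$ lies on an irreducible curve $C$ with $f^r(C)\subset C$ for some $r\ge1$. By Siegel's theorem, $C$ is rational.

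Let $\delta$ be the degree of $f^r|_C$. It is a residue degree for $f^r$, so $\delta\le\lambda_2^r$ by (2.2). By the theory of heights on $\mathbb P^1$, we have $h_{n_0+rn}\asymp\delta^n$ if $\delta\ge2$, and $h_{n_0+rn}=O(n)$ if $\delta=1$.

Since $h_{n+1}\ll h_n$, it follows that $\alpha(P)=\delta^{1/r}\le\lambda_2$, and that $h_n\asymp\alpha(P)^n$ when $\delta\ge2$. By Lemma 2.1, $\alpha(P)\le\lambda$. Equality gives alternative 1, and strict inequality gives alternative 2.

*Non-vanishing.* Suppose first that $\nu$ is not divisorial, and fix an embedding $k\subset\mathbb C$. Near the fixed point in (F3), the archimedean local height is comparable to $-\log|z_1|$ or to $-\log|z_1z_2|$, according to the case. So it is $\gg\lambda^n$ along every orbit in $\mathbb C^2$ starting near that point. Algebraic points are dense in $\mathbb C^2$, so $\hat h\not\equiv0$.

Suppose now that $\nu$ is divisorial, and use $z,u,g,B$ from §4.2. Write $(z\circ f)/z^\lambda$, $z^bx$, $u\circ f$ and $z^by$ in lowest terms. Let $G(u)$ be the product, evaluated at $z=0$, of the four denominators and the first two numerators. Its zeros lie in $B$.

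There is a finite place $v$ at which these polynomials are integral, and at which the reduction of $g$ has a cycle in the affine line avoiding the zeros of the reduction of $G$. If $e\ge2$, reduce a cycle of $g$ disjoint from $B$ modulo a large prime. If $e=1$, use that the reduction of $g$ modulo a large prime has finite order.

Take an algebraic point with $0<|z_0|_v<1$ and with $u_0$ reducing into this cycle. By induction, $|z_n|_v=|z_0|_v^{\lambda^n}$ and $|x(P_n)|_v=|z_n|_v^{-b}$. So this point has positive canonical height. ∎

### Proof of Theorem B

If $\lambda_2<\lambda^2$, combine Proposition 3.1 with Theorems 4.1 and 5.1.

Suppose $\lambda_2=\lambda^2$. By Lemma 2.1, only the lower bound $h_n\gg n^l\lambda^n$ is needed. This bound is unaffected by polynomial conjugation or by passing to an iterate. We use (F4).

*The case $l=0$.* Here $f$ extends to a surjective, hence finite, endomorphism of a $\mathbb Q$-factorial compactification $X$. The preimage of the boundary lies in the boundary, so $f$ permutes the boundary components $E_i$. After passing to an iterate, $f^*E_i=d_iE_i$. Since $\deg f^n\gg d_i^n$, we have $d_i\le\lambda$.

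The $E_j$ span $\operatorname{Pic}(X)_{\mathbb Q}$. So for each $i$ there is $j$ with $E_i\cdot E_j\ne0$, and then $d_id_j=\lambda_2=\lambda^2$. Hence all $d_i$ equal $\lambda$, and $f^*H\sim\lambda H$ for an ample divisor $H$. By [CS], $h_H(P_n)\asymp\lambda^n$ for every infinite orbit. Since $h_H(P_n)=O(h_n)$, we obtain $h_n\gg\lambda^n$.

*The case $l=1$.* Put $f$ in the skew product form of (F4), and write $P_n=(x_n,y_n)$. By density, $x_0$ is not preperiodic for $p$, so $h(x_n)\asymp\lambda^n$.

We first show that $h_n/\lambda^n$ is unbounded. Let $F=D(x)$. Then $F\cdot L=1$, $F^2=0$ and $f^*F=f_*F=\lambda F$. By (2.1),
$$\Big\|\frac{f^{m*}L}{\deg f^m}-F\Big\|^2\le\frac{2\lambda^m}{\deg f^m}\to0.$$
If $h_n=O(\lambda^n)$, then $h_n\asymp h(x_n)\asymp\lambda^n$. Any $\gamma\in\Omega$ then satisfies $\gamma\cdot F>0$, and $\gamma\cdot f^{m*}L=O(\lambda^m)$ by (3.1). This contradicts the displayed convergence.

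So there is $v\in S$ such that $s_n=\lambda^{-n}\log^+|y_n|_v$ is unbounded. If $|x_n|_v$ were bounded, we would have $s_{n+1}\le s_n+O(\lambda^{-n})$, which is impossible. Hence $\log|x_n|_v=c\lambda^n+O(1)$ for some $c>0$.

When $n$ and $s_n$ are large enough, the term $A(x_n)y_n^\lambda$ dominates $y_{n+1}$. This gives
$$s_{n+1}=s_n+\frac{c\deg A}{\lambda}+O(\lambda^{-n}).$$
So the condition that $s_n$ is large persists, and $s_n\gg n$. Thus $h_n\gg n\lambda^n$. ∎

**Example 6.1.** The map $f_0(x,y)=(y(x+y),\,x(x+y))$ has $\lambda_1=\lambda_2=2$. It sends $(t,0)$ to $(0,t^2)$ and $(0,t)$ to $(t^2,0)$. Let $\sigma(x,y)=(x,y+x^2)$, $f=\sigma f_0\sigma^{-1}$ and $P=\sigma(2,0)$. Then $2^{-n}h(f^nP)$ equals $2\log2$ for even $n$ and $\log2$ for odd $n$. So the density hypothesis in the last assertion of Theorem A cannot be dropped.
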